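\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\WF}{WF}
\newcommand{\Ob}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Weyl's law for the resonances of generic convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In odd dimensions we prove Weyl's law $N(r)\sim Cr^n$ for the number of all scattering resonances of almost every smooth obstacle close to a ball. For almost every strictly convex obstacle, with no pinching condition, we prove Weyl's law in a conic neighbourhood of the real axis. For almost every obstacle of any shape, each sector of the lower half-plane contains $\asymp r^n$ resonances. The boundary condition is Dirichlet, with a generic boundary, or Robin, with a fixed boundary and a generic coefficient.
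\end{abstract}
\maketitle

\section{Introduction and statement of the results}

Let $n\ge3$ be odd and let $\Ob\subset\R^n$ be a nonempty bounded open set with smooth boundary and connected exterior. We consider $-\Delta$ outside $\Ob$ with the Dirichlet condition, or with a Robin condition $\partial_\nu u+\eta u=0$, $\eta\in C^\infty(\partial\Ob;\R)$. Its resonances are the poles of the continuation of $(-\Delta-\lambda^2)^{-1}$ to $\Im\lambda<0$. Let $N(r)$ be the number of resonances with $|\lambda|\le r$, and $N(r,\theta)$ the number of those that also satisfy $-\theta\le\arg\lambda<0$, counted with multiplicity. Melrose \cite{Me} proved that $N(r)=O(r^n)$. Our aim is to prove asymptotic formulas of this order for obstacles with no symmetry.

The results hold almost surely, in the following sense. Fix any obstacle $\Ob_0$ and any $\eta_0$. Let $e_1,e_2,\dots$ be a real orthonormal basis of eigenfunctions of the Laplacian on $\partial\Ob_0$, ordered by eigenvalue. Fix $\alpha_j>0$ with
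\[
\alpha_j=O(j^{-\infty}),\qquad \log(1/\alpha_j)=O(j^\epsilon)\quad\text{for every }\epsilon>0,
\]
for instance $\alpha_j=c\,e^{-(\log j)^2}$. Put $a=\sum t_je_j$, with $t_j$ independent and uniform on $[-\alpha_j,\alpha_j]$. In the Dirichlet case we take $\partial\Ob=\{y+a(y)\nu(y):y\in\partial\Ob_0\}$, with the $\alpha_j$ so small that this stays in a tubular neighbourhood of $\partial\Ob_0$. In the Robin case we take $\Ob=\Ob_0$ and $\eta=\eta_0+a$. A statement holds for \emph{almost every obstacle} if it has probability one in each of these models. In particular it then holds on a $C^\infty$ dense set.

The constants come from one explicit operator. Let $J_\lambda$ act on $L^2(\Ob)$ with kernel $\int_{\Sp}e^{i\lambda(x-y)\cdot\omega}d\omega$, where $\Sp=S^{n-1}$, and let $s_j(J_\lambda)$ be its singular values. We set
\begin{equation}\label{F}
F(\lambda)=\sum_j\log^+s_j(J_\lambda),\qquad h_\Ob(\theta)=\lim_{r\to\infty}r^{-n}F(re^{-i\theta}),
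\end{equation}
when the limit exists.

\begin{thm}\label{t1}
There are $m_0$ and $\epsilon_0>0$, depending only on $n$, with the following property. If
\begin{equation}\label{pinch}
\partial\Ob=\{R(x)x:x\in\Sp\},\qquad\|R-1\|_{C^{m_0}}<\epsilon_0,
\end{equation}
then $h_\Ob(\theta)$ exists for $0<\theta<\pi$. For almost every obstacle satisfying \eqref{pinch},
\begin{equation}\label{weyl}
N(r)=(C_\Ob+o(1))r^n,\qquad C_\Ob=\frac n{2\pi}\int_0^\pi h_\Ob(\theta)\,d\theta-\frac{2\vol(B^n)\vol(\Ob)}{(2\pi)^n}>0,
\end{equation}
where $B^n$ is the unit ball.
\end{thm}

Near the real axis no pinching is needed. Strictly convex means that the second fundamental form is positive definite.

\begin{thm}\label{t2}
For every strictly convex $\Ob$ there are $\theta_0>0$ and a positive, strictly increasing function $c_\Ob$ on $(0,\theta_0)$ such that the following holds. For almost every strictly convex obstacle,
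\[
N(r,\theta)=(c_\Ob(\theta)+o(1))r^n
\]
at every continuity point $\theta$ of $c_\Ob$. Under \eqref{pinch} one can take $\theta_0=\pi$.
\end{thm}

\begin{thm}\label{t3}
For almost every obstacle, convex or not, and every nonempty open sector $\Gamma\subset\{\Im\lambda<0\}$ with vertex $0$, there is $c>0$ such that $\Gamma\cap\{|\lambda|\le r\}$ contains at least $cr^n$ resonances for all large $r$.
\end{thm}

The coefficients $C_\Ob$ and $c_\Ob$ depend on the shape of the obstacle and not on the boundary condition. We do not know whether the exceptional sets are empty, so nothing is claimed for a prescribed coefficient such as $\eta=0$. The condition \eqref{pinch} is used only to prove that the limit in \eqref{F} exists for all $\theta$.

For the ball, \eqref{weyl} is due to Zworski \cite{Z1} and Stefanov \cite{St2}, who separate variables. To our knowledge it was not known for any other obstacle. The general lower bound is $N(r)\ge cr^{n-1}$, by Lax--Phillips \cite{LP} and Beale \cite{Be}. Lower bounds of order $r^n$ were obtained by Stefanov \cite{St1} under trapping assumptions and by Christiansen \cite{C2} in even dimensions. Strictly convex obstacles have a cubic resonance-free region \cite{BLR,HL,SZ1}. Under a pinching condition, Sj\"ostrand--Zworski \cite{SZ2} (Dirichlet) and Jin \cite{J} (Neumann and Robin) proved Weyl's law in finitely many cubic bands below that region. These bands contain $O(r^{n-1})$ of the resonances counted here. For potentials supported in a ball, generic lower bounds and generic asymptotics are known \cite{CH,DV,DN,Cu}. There the constant is that of the ball, and the proofs start from a radial potential which attains it. Sj\"ostrand \cite{S3} proved a probabilistic Weyl law for semiclassical resonances of potentials near the real axis.

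\subsection*{Outline of the proof}
Section \ref{s2} expresses the scattering determinant $D$ through $J_\lambda$ and bounds $\log|D|$ by $F$, as Stefanov \cite{St2} does for a ball.

Section \ref{s3} shows that this bound is almost surely sharp, for every shape. We follow the scheme of Hager, Sj\"ostrand and Bordeaux Montrieux \cite{HS,S2,BS}: find one good perturbation, using complex symmetry, and then apply Cartan's estimate. We find the perturbation by maximizing a penalized determinant.

Sections \ref{s4} and \ref{s5} prove that the limit in \eqref{F} exists. We construct a transform, of the kind studied in \cite{S1}, which turns $J_\lambda$ into the identity map between two weighted spaces of holomorphic functions. Then $F$ becomes the logarithm of a ratio of volumes, and a theorem of Berman--Boucksom \cite{BB} applies. A related use of potential theory, for exponentially small singular values of $\bar\partial$, appears in \cite{HSV}. The theorems are proved in Section \ref{s6}.

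\section{Preliminaries and reduction of the problem}\label{s2}

We write
\[
\lambda=re^{-i\theta},\qquad k=i\lambda=r\sigma,\qquad\sigma=\sin\theta+i\cos\theta .
\]
Unless stated otherwise, $r$ is large and $\theta$ lies in a compact subset of $(0,\pi)$. A \emph{solution} means a solution of $(-\Delta+k^2)u=0$. Since $k^2$ stays away from the negative axis, the interior and exterior boundary problems for this equation satisfy the usual elliptic estimates, with constants $r^C$. The decaying fundamental solution is $G_k$. Products $z\cdot z'$ and $z^2=z\cdot z$ of complex vectors are bilinear.

\subsection{The function $F$}
Let $\Ob_r$ be the $r^{-3}$-neighbourhood of $\Ob$ in $\C^n$. Let $\mathbf B\subset\C^n$ be a ball centred at $0$ with $\overline\Ob\subset\frac14\mathbf B$.

\begin{lem}\label{markov}
For each $l$ there is $C$ such that, for every $A$, all large $r$ and all $u$ holomorphic in $\mathbf B$,
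\[
\|u\|_{C^l(\Ob_r)}\le r^C\|u\|_{L^2(\Ob)}+e^{-Ar}\|u\|_{L^2(\mathbf B)}.
\]
The same holds on the products $\Ob_r^2$, $\Ob^2$, $\mathbf B^2$.
\end{lem}
\begin{proof}
On $\frac12\mathbf B$, $u$ differs from its Taylor polynomial of degree $C_Ar$ by at most $e^{-(A+1)r}\|u\|_{L^2(\mathbf B)}$. Apply to that polynomial the Markov and Nikolskii inequalities, which hold on every domain with the cone property.
\end{proof}

\begin{lem}\label{basic}
(a) For every $A$, the operator on $L^2(\mathbf B)$ with the kernel of $J_\lambda$ has norm at most $e^{Cr}$, and is the sum of an operator of rank $O_A(r^{n-1})$ and one of trace norm at most $e^{-Ar}$.

(b) $F$ changes by $O(r^{n-1}\log r)$ if $L^2(\Ob)$ is replaced by $L^2(\partial\Ob)$ or $L^2(\Ob_r)$, or if $\partial\Ob$ is moved by $O(r^{-4})$ in $C^2$.

(c) $F$ is subharmonic in $\lambda$, and $cr^n\le F\le Cr^n$. The upper bound is uniform in $\theta$.
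\end{lem}
\begin{proof}
Write $J_\lambda=EWE^t$, where $Ef(x)=\int_\Sp e^{kx\cdot\omega}f(\omega)d\omega$ and $Wf(\omega)=f(-\omega)$. Truncating the exponential series at degree $C_Ar$ gives (a), and hence the upper bound in (c).

Let $R_1,R_2$ be the restriction maps from holomorphic solutions in $L^2(\mathbf B)$ to two of the spaces in (b). Solutions satisfy $\|u\|_{L^2(\Ob)}\le r^C\|u\|_{L^2(\partial\Ob)}$. So Lemma \ref{markov} gives $\|R_1u\|\le r^C\|R_2u\|+e^{-Ar}\|u\|$, that is, $R_1=O(r^C)R_2+O(e^{-Ar})$. For large $A$ it follows that $s_j(R_1J_\lambda R_1^t)\le r^Cs_j(R_2J_\lambda R_2^t)+1$. With (a) this proves (b).

We have $F=\max_{p\ge0}\log\|\bigwedge^pJ_\lambda\|$, which is subharmonic and increases with $\Ob$. For a ball of radius $\epsilon$ the singular values are
\[
(2\pi)^n\int_0^\epsilon|kt|^{2-n}|I_{l+n/2-1}(kt)|^2t^{n-1}dt,
\]
with the multiplicity of the spherical harmonics of degree $l$. By the uniform asymptotics of Bessel functions \cite{O} they exceed $e^{cr}$ when $l\le cr$. This gives the lower bound.
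\end{proof}

\subsection{The scattering determinant}
Let $S$ be the scattering matrix and $D(\lambda)=\det S(-\lambda)$. We use the following known facts; see \cite{Z2,PZ} and \cite[\S\S2--3]{St2}. The function $D$ is meromorphic of order at most $n$. Up to finitely many exceptions it has no poles in $\Im\lambda\le0$, and its zeros there are the resonances, with multiplicity. There $\log|D|\le C|\lambda|^n$ for large $|\lambda|$. On the real axis $|D|=1$ and, by \cite{C1},
\begin{equation}\label{phase}
\arg D(\lambda)=2\pi(\tau_\Ob+o(1))\lambda^n,\qquad\tau_\Ob=(2\pi)^{-n}\vol(B^n)\vol(\Ob).
\end{equation}

Let $H$ be the space of holomorphic solutions in $L^2(\Ob_r)$. For $u\in H$ let $U=u+u^s$ satisfy the boundary condition, where $u^s$ is a decaying solution outside $\Ob$. Put $Bu=\partial_\nu U$ in the Dirichlet case and $Bu=U|_{\partial\Ob}$ in the Robin case. Green's formula gives
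\begin{equation}\label{green}
u(x)=\int_{\partial\Ob}\big(G_k(x-y)\partial_\nu U(y)-U(y)\partial_{\nu_y}G_k(x-y)\big)dy,\qquad x\in\Ob.
\end{equation}
From this and elliptic regularity,
\begin{equation}\label{B}
\|u\|_{L^2(\Ob)}\le r^C\|Bu\|_{L^2(\partial\Ob)},\qquad\|Bu\|_{C^1(\partial\Ob)}\le r^C\|u\|_H .
\end{equation}
With a suitable $c_n\ne0$, define the symmetric bilinear form
\[
K(u,v)=c_nk^{n-2}\int_{\partial\Ob}(v\,\partial_\nu U-U\partial_\nu v).
\]
The standard formula for the far field says that $S(-\lambda)-I$ has kernel $K(e^{-kx\cdot\omega'},e^{kx\cdot\omega})$. We regard $K$ as a map from $H$ to its dual $H'$, and the kernel of $J_\lambda$ as a symmetric map $J:H'\to H$. Then $\|K\|\le r^C$. Cyclicity of the determinant, Weyl's inequality and Lemma \ref{basic} give
\begin{equation}\label{upper}
D=\det(I+JK),\qquad\log|D|\le F+Cr^{n-1}\log r.
\end{equation}

\section{Random perturbations}\label{s3}

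\begin{prop}\label{as}
For almost every obstacle, $r^{-n}(\log|D(r\lambda)|-F(r\lambda))\to0$ in $L^1$ on every compact subset of $\{\Im\lambda\le0\}\setminus\{0\}$.
\end{prop}

The possible functions $a$ form a compact subset of $C^\infty$, and all constants below are uniform on it.

\subsection{One good perturbation}
Fix $\lambda$ and one value of $a$. Consider $a+\sum_{j\le m}t_je_j$, where $m=\lfloor r^{C_1}\rfloor$ and $C_1$ is chosen below. The space $H$, the map $B$ and the number $F$ refer to $t=0$.

The form $K(t)$ extends holomorphically to $\{t\in\C^m:|t|\le r^{-C}\}$, with norm at most $r^C$. In the Robin case this follows from a Neumann series. In the Dirichlet case
\[
K(u,v)=c_nk^{n-2}\Big(\int_\Ob(\nabla u\cdot\nabla v+k^2uv)+\int_{\R^n\setminus\Ob}(\nabla u^s\cdot\nabla v^s+k^2u^sv^s)\Big).
\]
Pull this back by $x\mapsto x+\sum t_jV_j(x)$, where $V_j$ is a compactly supported extension of $e_j\nu$, constant along the normals of $\partial\Ob_0$ near $\partial\Ob$. The coefficients and the pullbacks of $u,v$ are holomorphic in $t$, and a Neumann series applies again. The Hadamard variation formula gives, in both cases,
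\begin{equation}\label{had}
\partial_jK(0)(u,v)=k^{n-2}\int_{\partial\Ob_0}e_j\,w\,Bu\,Bv .
\end{equation}
Here $\partial\Ob$ is identified with $\partial\Ob_0$, and $w$ is smooth, nowhere zero and independent of $\lambda$. It is $c_n$ times a normal velocity and a Jacobian in the Dirichlet case, and $-c_n$ in the Robin case. The bound \eqref{upper} holds for $D(t)=\det(I+JK(t))$ with $t$ complex.

\begin{lem}\label{good}
Let $\delta=\exp(-r^{1/4})$. If $\log|D(0)|\ge-r^{n+1}$, there is $t\in\C^m$ with $|t|\le\delta$ and $\log|D(t)|\ge F-Cr^{n-3/4}$.
\end{lem}
\begin{proof}
Let $t$ maximize $\log|D(t)|-3r^{n+1}\delta^{-2}|t|^2$ on $|t|\le\delta$. By \eqref{upper} it is an interior point. An upper bound for the real part of a complex quadratic form also bounds its modulus. So at $t$
\begin{equation}\label{hess}
|\partial_i\partial_j\log D|\le r^C\delta^{-2},\qquad i,j\le m.
\end{equation}
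Put $\G=(I+JK)^{-1}J$. It is a symmetric kernel in $H\otimes H$, and
\begin{equation}\label{second}
\partial_i\partial_j\log D=\tr(\G\,\partial_i\partial_jK)-\tr(\G\,\partial_iK\,\G\,\partial_jK).
\end{equation}
Let $\Lambda=\max(2,\|\G\|_{HS})$. We claim that $\Lambda\le r^C/\delta$, and may assume $\Lambda>2$.

The identity $\G=J-JKJ+JK\G KJ$ shows that $\G$ extends to $\mathbf B^2$ with norm at most $e^{Cr}\Lambda$. By Lemma \ref{markov} and \eqref{B}, the function $g=(B\otimes B)\G$ satisfies $\|g\|_{L^2}\ge r^{-C}\Lambda$ and $\|g\|_{C^1}\le r^C\Lambda$. So $\tilde g(x,y)=w(x)w(y)g(x,y)^2$ has $L^2$ norm at least $r^{-C}\Lambda^2$ and $H^1$ norm at most $r^C\Lambda^2$. These exponents do not depend on $C_1$. For large $C_1$ it follows that some $i,j\le m$ satisfy
\[
\Big|\iint\tilde g(x,y)e_i(x)e_j(y)\,dx\,dy\Big|\ge r^{-C}\Lambda^2 .
\]
By \eqref{had} and the symmetry of $g$, the last trace in \eqref{second} is $k^{2n-4}$ times this integral, up to $O(r^C\delta\Lambda^2)$. The first trace is $O(r^C\Lambda)$, by $\G=(I-\G K)J$ and Lemma \ref{basic}(a). Now \eqref{hess} proves the claim.

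Let $Y=\max(I,(JJ^*)^{1/2})$ and $P=(I+JK)^{-1}$. Since $P=I-\G K$ and $PJ=\G$, we have $\|PY\|\le r^C\Lambda$. Since $P=I-JKP$, the operator $PY-I$ is the sum of one of rank $O(r^{n-1})$ and one of trace norm at most $1$. Therefore
\[
\log\det Y-\log|D|=\log|\det PY|\le Cr^{n-1}\log(r^C\Lambda)\le Cr^{n-3/4}.
\]
Finally $\log\det Y=F+O(r^{n-1}\log r)$ by Lemma \ref{basic}(b).
\end{proof}

\subsection{Proof of Proposition \ref{as}}
We use Cartan's estimate \cite[Ch.~I]{Le} in this form. If $f$ is holomorphic with $|f|\le1$ on $|\zeta|\le4$, and $|f|\ge e^{-A}$ somewhere in $|\zeta|\le1$, then
\begin{equation}\label{cartan}
|\{s\in[0,1]:|f(s)|<e^{-TA}\}|\le Ce^{-cT}.
\end{equation}
We claim that for fixed $\lambda$
\begin{equation}\label{prob}
\mathbb P\big(-r^{n+1}\le\log|D(\lambda)|\le F(\lambda)-r^{n-1/2}\big)\le1/r .
\end{equation}
Condition on the $t_j$ with $j>m$. For large $r$ we have $\alpha_j\ge\delta$ for $j\le m$. So $\prod_{j\le m}[-\alpha_j,\alpha_j]$ can be divided into boxes with sides between $\delta/2m$ and $\delta/m$. It suffices to treat a box $Q$ containing a point where $\log|D|\ge-r^{n+1}$. Take that point as origin. On $Q$, $F$ is constant up to $O(r^{n-1}\log r)$.

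Call the difference between the two sides of the inequality \eqref{upper} the deficit. Lemma \ref{good} gives a complex point $t$ with deficit $O(r^{n-3/4})$. Applying \eqref{cartan} on the line $\Re t+\zeta\Im t$ gives a real point of norm at most $2\delta$ with deficit $O(r^{n-3/4})$. Applying it on the segment from there to the centre of $Q$ gives a point of $Q$ with deficit $O(r^{n-3/4}\log r)$. Apply it once more on each segment from this point to $\partial Q$, and integrate in polar coordinates. The proportion of $Q$ with deficit above $r^{n-1/2}/2$ is at most $Cm\exp(-cr^{1/4}/\log r)$. This proves \eqref{prob}.

Integrate \eqref{prob} over the dyadic pieces of a closed subsector of the lower half-plane, and sum. Almost surely, the proportion of the $l$-th piece on which the event in \eqref{prob} occurs tends to $0$. Since $D$ has order at most $n$, we have $\int_0^{2\pi}|\log|D(re^{i\theta})||\,d\theta=O(r^{n+1/2})$. So the proportion where $\log|D|<-r^{n+1}$ also tends to $0$. With \eqref{upper}, this gives the asserted convergence in measure.

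On a fixed half-annulus the functions $C-r^{-n}\log|D(r\lambda)|$ are positive and superharmonic, and no subsequence tends to $+\infty$. By the Riesz representation they are bounded in $L^p$ for $1<p<2$, locally up to the real axis. Hence they are uniformly integrable, and the convergence holds in $L^1$. \qed

\section{Reduction to a model problem}\label{s4}

In this section and the next, $\Ob$ is strictly convex and contains $0$, and $\theta\in(0,\pi/2]$ is fixed. This range suffices because $F(-\bar\lambda)=F(\lambda)$. By Lemma \ref{basic}(b) we may let $J=J_\lambda$ act on $L^2(\partial\Ob)$. We write $\|\cdot\|$ for the norm of that space and $s_j$ for the singular values. Wave front sets are semiclassical, with parameter $1/r$.

Let $Z=\{z\in\C^n:z^2=1\}$. Its points have the form $z=\cosh b\,z_0+i\sinh b\,z_1$, with $z_0,z_1$ real and orthonormal and $b=b(z)\ge0$. The function $b$ is plurisubharmonic, being the maximum of $\log|z\cdot(e+ie')|$ over orthonormal pairs $e,e'$. Put $Z_\beta=\{b<\beta\}$.

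\subsection{Coherent families}
Let $w_z(y;r)$ be smooth in $y\in\partial\Ob$ and holomorphic in $z$ near $\overline{Z_\beta}$. We call it \emph{coherent on $Z_\beta$ with weight $\Phi$} if there is a smooth map $z\mapsto y(z)$ with these properties.
\begin{itemize}
\item Near the graph of $y(z)$, $w_z(y)$ is $e^{r\varphi(z,y)}$ times an elliptic classical symbol in $r$. The phase $\varphi$ is smooth, and holomorphic in $z$.
\item $\Re\varphi(z,\cdot)$ has a nondegenerate maximum $\Phi(z)$ at $y(z)$, and $\det\varphi''_{zy}\ne0$ there.
\item The map $\kappa(z)=(y(z),\Im\varphi'_y(z,y(z)))\in T^*\partial\Ob$ is injective.
\item Outside any neighbourhood of the graph, $w_z(y)=O(e^{r(\Phi(z)-c)})$ for some $c>0$.
\end{itemize}
Then $\kappa$ is an embedding, and $\Phi$ is strictly plurisubharmonic:
\begin{equation}\label{levi}
\Phi''_{z\bar z}=\tfrac14\,\varphi''_{zy}(-\Re\varphi''_{yy})^{-1}\overline{\varphi''_{yz}}.
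\end{equation}
Put $T\phi(z)=\int w_z\phi\,dy$, so that $|T\phi|\le r^Ce^{r\Phi}\|\phi\|$. Let $\mathcal H$ be the space of holomorphic functions in $L^2(Z_\beta,e^{-2r\Phi})$.

\begin{lem}\label{fbi}
(a) If $\|\phi\|\le r^C$ and $e^{-r\Phi}T\phi=O(r^{-\infty})$ on an open set $\Omega$, then $(y,-\xi)\notin\WF(\phi)$ for $(y,\xi)\in\kappa(\Omega)$.

(b) For each compact $Y\subset Z_\beta$ there is a linear map $R:\mathcal H\to L^2(\partial\Ob)$ of norm at most $r^C$ such that $\|e^{-r\Phi}(g-TRg)\|_{L^2(Y)}=o(1)\|g\|_{\mathcal H}$.
\end{lem}
\begin{proof}
When $z$ is parametrized by $\kappa(z)$, the operator $e^{-r\varphi(z,y(z))}T$ is an FBI transform. For a cutoff $\chi\ge0$, the operator $T^*\chi e^{-2r\Phi}T$ is therefore a power of $r$ times a pseudodifferential operator. It is elliptic at $(y,-\xi)$ when $(y,\xi)\in\kappa(\{\chi>0\})$; see \cite{MS,WZ}. This gives (a).

For (b), consider $\mathcal K(z,z')=\int w_z\overline{w_{z'}}\,dy$. Since $\kappa$ is an embedding, Gaussian decay and integration by parts give
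\[
|\mathcal K(z,z')|\le C_lr^{\gamma}\langle\sqrt r(z-z')\rangle^{-l}e^{r\Phi(z)+r\Phi(z')}\quad\text{for all }l,
\]
where $r^\gamma$ is the order of $e^{-2r\Phi}\mathcal K$ on the diagonal. For $|z-z'|\le Ar^{-1/2}$ we may freeze the amplitude and replace $\varphi$ by its quadratic Taylor polynomial at $(z,y(z))$, with relative error $o(1)$. For a quadratic phase, $\mathcal K$ is a positive multiple $c_r(z)$ of the Bergman kernel \cite[Ch.~13]{Z3}. By the mean value property, that kernel reproduces $g(z)$ from an ellipsoid of the Levi form of radius $Ar^{-1/2}$, up to a factor $1+O(e^{-cA^2})$. Take $Rg=\int\overline{w_z}\,\chi\,c_r^{-1}g\,e^{-2r\Phi}$, with $\chi=1$ near $Y$. Schur's lemma, with $r\to\infty$ and then $A\to\infty$, gives (b).
\end{proof}

\begin{lem}\label{freq}
There is $\Xi$, depending only on the diameter of $\Ob$ and on an upper bound for its curvature, with the following property. Let $u=J\phi$ along a sequence $r\to\infty$, with $\|u\|\ge\|\phi\|$ and $\sup_\Ob|u|=1$. Then $\WF(u|_{\partial\Ob})$ meets $\{|\xi|\le\Xi\}$.
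\end{lem}
\begin{proof}
We have $|u|\le e^{Cr}$ on $\mathbf B$. So near $\overline\Ob$, $u$ is within $e^{-r}$ of a polynomial of degree $C'r$. Each boundary point lies on a sphere of fixed radius $R_0$ contained in $\overline\Ob$. By Bernstein's inequality, the $l$-th derivative of the polynomial along great circles of such a sphere is at most $2(C'r/R_0)^l$. In particular $u|_{\partial\Ob}$ has Lipschitz constant $O(r)$.

Dilate by $r$ around a maximum point of $|u|$ in $\overline\Ob$. By the H\"older estimates up to the boundary, a subsequence converges to a bounded nonzero solution of $(\Delta-\sigma^2)U=0$ in $\R^n$ or in a half-space. Since $\xi^2+\sigma^2\neq0$ for real $\xi$, the first case is impossible. By odd reflection, for the same reason, the boundary value $U_0$ is not zero. The dilated spheres converge to the boundary plane, so $|\partial_e^lU_0|\le2(C'/R_0)^l$ for all unit $e$ in that plane. Thus $\widehat U_0$ is supported in $|\xi|\le C'/R_0$. Take $\Xi=2C'/R_0$. If the wave front set missed $\{|\xi|\le\Xi\}$, then $\widehat U_0$ would vanish for $|\xi|<\Xi$, a contradiction.
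\end{proof}

\subsection{A criterion for the limit}
Given $\rho>0$ and an embedding $\gamma:\Sp\to\Ob$, define
\begin{equation}\label{T}
\T u(z)=\int_\Sp e^{r(z\cdot x-1)/\rho}u(\gamma(x))\,dx,
\end{equation}
and for $y\in\partial\Ob$
\[
v_z(y)=\T[G_k(\cdot-y)](z),\qquad w_z(y)=\T[J(\cdot,y)](z).
\]

\begin{prop}\label{crit}
Suppose that for some $\rho,\gamma$ and $0<3\beta<b_0$, all independent of $r$:
\begin{enumerate}
\item[(i)] $v_z$ is coherent on $Z_{3\beta}$ with weight $\Phi_0$, and its map $\kappa$ sends $Z_\beta$ onto a set containing $\{|\xi|\le\Xi\}$;
\item[(ii)] $w_z$ is coherent on $Z_{b_0}$ with weight $\Phi_1$;
\item[(iii)] there is a continuous plurisubharmonic $\Psi\le\Phi_1$ on $Z_{b_0}$, equal to $\Phi_1$ outside a compact subset, with $\Psi\le\Phi_0$ on $Z_{3\beta}$.
\end{enumerate}
Then the limit $h_\Ob(\theta)$ exists.
\end{prop}
\begin{proof}
Choose a continuous $\tilde\Phi_0\ge\Phi_0$ on $\overline{Z_{2\beta}}$, equal to $\Phi_0$ on $Z_\beta$ and larger than $\Phi_1$ on $\partial Z_{2\beta}$. Put
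\[
\|g\|_0=\sup_{Z_{2\beta}}|g|e^{-r\tilde\Phi_0},\qquad\|g\|_1=\sup_{Z_{b_0}}|g|e^{-r\Phi_1},\qquad\|g\|_2=\max(\|g\|_0,\|g\|_1).
\]
Both $\|\cdot\|_1$ and $\|\cdot\|_2$ are sup norms on $\overline{Z_{b_0}}$ with continuous weights. Let $\mathcal A$ be the space of restrictions to $Z$ of polynomials of degree at most $C_2\lceil r\rceil$, where $C_2$ is a large integer. It has dimension $O(r^{n-1})$.

We use \cite[Theorem A]{BB}. It concerns a big line bundle $\mathcal L$ on a compact complex manifold of dimension $n-1$, and two sup norms on $H^0(p\mathcal L)$ given by continuous weights on nonpluripolar compact sets. It says that $p^{-n}$ times the logarithm of the ratio of the volumes of their unit balls converges as $p\to\infty$. The limit is proportional to a difference of Monge--Amp\`ere energies. This applies to $\mathcal A$, on the projective closure of $Z$, with $p=\lceil r\rceil$.

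Replace the two norms on $\mathcal A$ by Hilbert norms that agree with them up to factors $r^C$. Let $\mathfrak s_j\ge r^{-C}$ be the singular values of the identity from the first to the second. The theorem shows that $r^{-n}\sum\log\mathfrak s_j$ converges. It therefore suffices to prove
\begin{equation}\label{comp}
r^{-C}(1+s_j)\le\mathfrak s_j\le r^C(1+s_j)\quad(j\le\dim\mathcal A),\qquad s_j\le r^C\quad(j>\dim\mathcal A).
\end{equation}

\emph{Step 1.} We have $\T J\phi=\int w_z\phi$, so $\|\T J\phi\|_1\le r^C\|\phi\|$. By \eqref{green} for the Dirichlet problem, $u=J\phi$ is in $\Ob$ the single layer potential of a density $\psi$. By \eqref{B} and Lemma \ref{markov}, $\|\psi\|\le r^C(\|J\phi\|+\|\phi\|)$. Also $\T u=\int v_z\psi$. Hence
\begin{equation}\label{up0}
\|\T J\phi\|_0\le r^C(\|J\phi\|+\|\phi\|).
\end{equation}
Conversely,
\begin{equation}\label{low0}
\|J\phi\|\ge\|\phi\|\quad\Longrightarrow\quad\|\T J\phi\|_0\ge r^{-C}\|J\phi\|.
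\end{equation}
Otherwise there is a sequence as in Lemma \ref{freq} with $\|\T u\|_0=O(r^{-\infty})$. By (i) and Lemma \ref{fbi}(a), $\WF(\psi)$ misses $\{|\xi|\le\Xi\}$. The single layer operator on $\partial\Ob$ is a semiclassical pseudodifferential operator, because $\xi^2+\sigma^2\ne0$. So $\WF(u|_{\partial\Ob})$ also misses that set, contradicting Lemma \ref{freq}.

The function $\T J\phi$ is entire on $\C^n$, and is $O(e^{Cr}\|\phi\|)$ on any fixed ball. For large $C_2$, its Taylor polynomial $g\in\mathcal A$ satisfies $\|g-\T J\phi\|_2\le\|\phi\|$. Suppose $s_j\ge1$, and let $\phi$ range over the span of the first $j$ singular vectors. Then $\|g\|_1\le r^C\|\phi\|$ and $\|g\|_2\ge(r^{-C}s_j-1)\|\phi\|$. The min-max principle gives the first and last inequalities in \eqref{comp}.

\emph{Step 2.} Let $\mathcal H$ be the space associated with $w_z$. Take $\chi\in C_c^\infty(Z_{b_0})$ equal to $1$ near $\overline{Z_{3\beta}}$ and near the support of $\Phi_1-\Psi$. Let $R$ be given by Lemma \ref{fbi}(b) with $Y=\operatorname{supp}\chi$. For $g\in\mathcal H$ put $\tilde g=g-\T JRg$.

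H\"ormander's $L^2$ estimate holds on the bounded pseudoconvex domain $Z_{b_0}$, with a constant independent of the plurisubharmonic weight \cite[Ch.~VIII]{De}. So the minimal solution of $\bar\partial f=\tilde g\,\bar\partial\chi$ satisfies $\|e^{-r\Psi}f\|_{L^2}=o(1)\|g\|_{\mathcal H}$. We obtain a linear decomposition into holomorphic functions,
\[
g=\T JRg+g'+g'',\qquad g'=\chi\tilde g-f,\quad g''=(1-\chi)\tilde g+f.
\]
By (iii), $\|g'\|_{\mathcal H}\le\frac12\|g\|_{\mathcal H}$. On $Z_{3\beta}$ we have $g''=f$, so (iii) and the mean value inequality give $\|g''\|_0\le r^C\|g\|_{\mathcal H}$. Repeat the decomposition with $g'$, and sum. This gives a linear map $g\mapsto\phi$ with
\[
\|\phi\|+\|g-\T J\phi\|_0\le r^C\|g\|_1,\qquad g\in\mathcal A .
\]
On a subspace of $\mathcal A$ of codimension less than $j$ we have $\|J\phi\|\le s_j\|\phi\|$. There \eqref{up0} gives $\|g\|_2\le r^C(1+s_j)\|g\|_1$. This completes the proof of \eqref{comp}.
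\end{proof}

\section{Construction of the transform}\label{s5}

We now verify the hypotheses of Proposition \ref{crit}. The surface $X=\gamma(\Sp)$ will be analytic, strictly convex and just inside $\partial\Ob$. Constants in estimates of \emph{phases} are independent of $\theta$ and $\rho$, except in \S\ref{far}, where they may depend on a lower bound for $\theta$. No uniformity is needed for amplitudes, since $r\to\infty$ with all other parameters fixed.

We deform contours in \eqref{T} by complex rotations, which preserve the volume form. If $\gamma$ is holomorphic near $\overline{Z_{b(z)}}$, we can use the rotation by the angle $ib$ that takes $z_0$ to $z$. The new contour $\Sp_z$ lies in $\overline{Z_{b(z)}}$. On it $z\cdot x-1$ is real and comparable to $-|x-z|^2$.

\subsection{The family $v_z$}

\begin{lem}\label{v}
Let $\gamma$ extend holomorphically to $Z_{\sqrt\rho}$. Assume fixed bounds on the derivatives of $\gamma$ and $\gamma^{-1}$, and a fixed positive lower bound on the curvature of $X$. Suppose that $\partial\Ob$ is the normal graph over $X$ of a function $\delta>0$ with $\|\delta\|_{C^2}\le(\rho\theta)^{N_0}$. If $N_0$ and $A$ are large and $\rho$ is small, then (i) holds with $\beta=A\rho$, and $\Phi_0=O(\rho)$.
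\end{lem}
\begin{proof}
Write $y=\gamma(x')+\delta\nu$, where $\nu$ is the exterior normal of $X$ at $\gamma(x')$. By convexity, $(y-\gamma(x))\cdot\nu>0$ for all $x\in\Sp$. The Fourier representation of $G_k$ in the hyperplane $\nu^\perp$ gives
\[
v_z(y)=cr^{n-2}\int_{\nu^\perp}\int_\Sp e^{r\Theta}\,\frac{dx\,d\xi}{q},\qquad
\Theta=\frac{z\cdot x-1}\rho+(i\xi-q\nu)\cdot(\gamma(x')-\gamma(x))-\delta q,
\]
where $q=(\xi^2+\sigma^2)^{1/2}$ and $\Re q>0$. We treat $(z,x',\delta)$ as parameters.

First let $x'=z_0$ and $\delta=0$. Put $\Phi=(\cosh b-1)/\rho$, and define $\xi_0=O(A)$ by $\gamma'(z_0)^t\xi_0=\Im z/\rho$. On the real domain,
\[
\Re\Theta\le\Phi-c\langle\xi\rangle|x-z_0|^2,\qquad\nabla_x\Theta(z_0,\xi)=-i\gamma'(z_0)^t(\xi-\xi_0).
\]
For each $\xi$, apply to the $x$-contour the complex rotation that moves $z_0$, to first order, by $-ic'\rho^2\gamma'(z_0)^t(\xi-\xi_0)/\langle\xi\rangle$. We have $\Theta''_{xx}=O(\langle\xi\rangle/\rho)$. So for small $c'$ Taylor's formula gives, in the real parameters $(x,\xi)$ of the new contour,
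\[
\Re\Theta\le\Phi-c\langle\xi\rangle|x-z_0|^2-c\rho^2|\xi-\xi_0|^2/\langle\xi\rangle .
\]
This is a good contour through the nondegenerate critical point $(z_0,\xi_0)$.

Now let $|x'-z_0|+|\delta|\le\epsilon=(\rho\theta)^{N_1}$, and identify the planes $\nu^\perp$ by rotations. This changes $\Theta$ by $O(\epsilon\langle\xi\rangle)$. Since $|q|^2\ge c\theta$ for real $\xi$, the phase is holomorphic within a fixed power of $\rho\theta$ of the critical point. So for large $N_1$ the saddle point method \cite[\S2]{S1} applies. It gives $v_z(y)$ as $e^{r\varphi}$ times an elliptic symbol. The derivatives of the critical value $\varphi$ in the parameters, up to order three, are $O((\rho\theta)^{-C})$. When $\delta=0$ the critical point has $x=x'$. Substituting $\delta=\delta(x')$, we get
\[
\varphi=(z\cdot x'-1)/\rho+O((\rho\theta)^{N_0-C})\quad\text{in }C^2 .
\]
For large $N_0$ the maximum of $\Re\varphi$ is thus unique and nondegenerate, $\varphi''_{zy}$ is invertible, and $\kappa$ is $C^1$ close to the embedding $z\mapsto(z_0,\Im z/\rho)\in T^*\Sp$.

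If $|x'-z_0|\ge\epsilon/2$, we use $|G_k(y-\gamma(x))|\le r^Ce^{-r\sin\theta|y-\gamma(x)|}$ on the real contour. This gives $|v_z(y)|\le r^Ce^{r(\Phi-c\theta\epsilon^2)}$, which is exponentially smaller than the maximum when $N_0$ is large.
\end{proof}

\subsection{The phase of $w_z$}
Let $d(x,y)=((y-\gamma(x))^2)^{1/2}$, a two-valued function, and put $\omega=(y-\gamma(x))/d\in Z$. The kernel $J(\gamma(x),y)$ is a Bessel function of $kd$, and is $O(e^{|\Re kd|})$. As $n$ is odd, it is the sum over the two branches of $e^{kd}$ times a nonzero polynomial in $1/(kd)$. In particular
\begin{equation}\label{crude}
|w_z(y)|\le C\exp\Big(r\max_{x\in\Sp_z}\big(|\Re\sigma d(x,y)|-c|x-z|^2/\rho\big)\Big).
\end{equation}

Suppose that $|y-\gamma(z)|\le C|d(z,y)|$ and $|d(z,y)|\gg\rho$. For $x$ within $c|d|$ of $z$, and in the domain of $\gamma$, each branch is holomorphic, with $d'_x=O(1)$ and $d''=O(1/|d|)$. The phase $(z\cdot x-1)/\rho+\sigma d(x,y)$ then has a unique critical point $x=z+O(\rho)$. It is nondegenerate, and it is determined by
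\begin{equation}\label{zx}
z=(1-\rho^2\zeta^2)^{1/2}x+\rho\zeta,\qquad\zeta=\sigma\gamma'(x)^t\omega\in T_xZ .
\end{equation}
Move $\Sp_z$ by $O(\rho)$ near $z$, so that it passes through this point. The rest of the contour is negligible, since $|\Re\sigma d(x,y)|\le|\Re\sigma d(z,y)|+C|x-z|$ on $\Sp_z$. Thus $w_z(y)$ is the sum over the two branches of $e^{r\varphi}$ times an elliptic symbol, up to an error exponentially smaller than the larger term. Here
\begin{equation}\label{phi}
\varphi(z,y)=\sigma d(z,y)+\tfrac\rho2\sigma^2d'_x(z,y)^2+O(\rho^2/|d|),\qquad\varphi'_y=\sigma\omega|_{T_y\partial\Ob},
\end{equation}
with $\omega$ evaluated at the critical point. At a critical point of $\Re\varphi(z,\cdot)$ we therefore have
\begin{equation}\label{om}
\sigma\omega=i\xi+q\nu(y),\qquad\xi=\Im\varphi'_y,\quad q^2=|\xi|^2+\sigma^2 .
\end{equation}
Finally $\varphi''_{yz}=\sigma d''_{yx}\,\partial x/\partial z$. The form $d''_{yx}$ is $-1/d$ times the bilinear pairing of the projections to $\omega^\perp$ of the tangent spaces at $y$ and $\gamma(x)$. So, for bounded $\omega$,
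\begin{equation}\label{mixed}
\|(\varphi''_{yz})^{-1}\|\le\frac{C|d|}{|\omega\cdot\nu(y)|\,|\omega\cdot\nu(\gamma(x))|},\qquad\varphi''_{yy}=O(1/|d|).
\end{equation}

\subsection{Analysis near the real axis}

\begin{prop}\label{near}
For every strictly convex $\Ob$ there is $\theta_0>0$ such that $h_\Ob(\theta)$ exists for $0<\theta\le\theta_0$. One $\theta_0$ serves for all $\Ob$ satisfying \eqref{pinch}, if $m_0$ is large and $\epsilon_0$ is small.
\end{prop}
\begin{proof}
\emph{Choice of the surface.} Let $f_0\in C_c^\infty(\R^n)$ be, near $\overline\Ob$, a defining function of $\Ob$ with positive definite Hessian. Take an even $\chi\in C_c^\infty$ equal to $1$ near $0$, and put
\[
f=\chi(\theta^{1/20}D_x)f_0+\theta^{N},
\]
with $N$ large and fixed. Then $f$ is entire and has bounded derivatives for $|\Im x|\le\theta^{1/20}$. Also $f-f_0=\theta^N+O(\theta^{N+1})$ in $C^4(\R^n)$. Let $X\subset\Ob$ be the zero set of $f$ near $\partial\Ob$, and let $\gamma$ be its radial parametrization. It is holomorphic with bounded derivatives on $Z_{c\theta^{1/20}}$, and its inverse is $\pi(x)=x/\sqrt{x^2}$. We take
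\[
\rho=M\theta,\qquad b_0=\theta^{1/6},
\]
with $M$ fixed below. For large $N$ and small $\theta$, Lemma \ref{v} gives (i).

We need a description of complex chords. For $y\in\partial\Ob$ and real unit $\omega$, the function $t\mapsto(f(y-t\omega)-f(y))/t$ has derivative at least $c>0$ while $y-t\omega$ is near $\overline\Ob$. Its only zero is therefore a smooth positive multiple of $\omega\cdot\nabla f(y)$. By the implicit function theorem this extends to $|\Im\omega|,|\Im t|\ll\theta^{1/20}$. In that range, the equation $f(y-d\omega)=0$ has at most one solution with $|d|\ge\theta$, and it satisfies
\begin{equation}\label{chord}
d=\mu(y,\omega)\,\omega\cdot\nu(y)+O(\theta^{N-C}),\qquad|\omega\cdot\nu(y)|\asymp|\omega\cdot\nabla f(y-d\omega)|\asymp|d| .
\end{equation}
The solution exists when $|\omega\cdot\nu(y)|\gg\theta$. The function $\mu$ is holomorphic in $\omega$ with bounded derivatives, and $\mu\ge c>0$ for real $\omega$. The error in \eqref{chord} is small in $C^1$ as well, and is absorbed in the errors below.

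We prove (ii) separately for $b\le2L\theta$ and for $L\theta\le b\le2b_0$. Here $L\gg M$ is a constant, and $\theta$ is small in terms of both.

\emph{Transversal chords: $b\le2L\theta$.} Write $z=z_0+i\theta\upsilon+O(\theta^2)$. Up to $O(\theta^N)$ we may regard $y_0=\gamma(z_0)$ as a point of $\partial\Ob$. The map
\[
y\mapsto\zeta=\gamma'(z_0)^t(y-y_0)/|y-y_0|
\]
is a diffeomorphism of $\partial\Ob\setminus\{y_0\}$ onto the interior of a centred ellipsoid $\mathcal E$. Let $\ell(\zeta)=|y-y_0|$. In linear coordinates that make $\mathcal E$ the unit ball, $\ell=s\tilde\mu(\zeta,s)$, where $s=(1-|\zeta|^2)^{1/2}$ and $\tilde\mu$ is smooth and positive. Hence
\[
\ell''(e,e)=\big(-\tilde\mu/s+O(1)\big)\big(|e|^2+ds(e)^2\big),
\]
which is negative near $\partial\mathcal E$. We can therefore fix $M\ge1$, independent of $L$, so that $\ell-M|\zeta|^2/2$ has negative definite Hessian.

Put $P(\zeta)=\upsilon\cdot\zeta-M|\zeta|^2/2$. The function $\ell$ is positive inside $\mathcal E$ and has infinite slope at $\partial\mathcal E$. So $\ell+P$ has a unique maximum, which is interior and nondegenerate. By compactness it exceeds $\max_{\mathcal E}P$ by at least $3\epsilon'$, for some $\epsilon'=\epsilon'(L)>0$.

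Where $\ell\ge\epsilon'$, formula \eqref{phi} gives for the two branches
\[
\Re\varphi=\theta\big(\pm\ell(\zeta)+P(\pm\zeta)\big)+O(\theta^2)\quad\text{in }C^2 .
\]
Where $\ell\le2\epsilon'$, write $J(\cdot,y)$ as the integral of $e^{k(y-\cdot)\cdot\omega}$ over $\omega\in\Sp$. The same saddle point computation for each plane wave gives
\[
|w_z(y)|\le C\exp\big(r\theta(2\epsilon'+\max_{\mathcal E}P+O(\theta))\big).
\]
So $w_z$ has a single nondegenerate peak, on the branch $+$. By \eqref{mixed}, $\varphi''_{zy}$ is invertible there. At the peak $\omega\cdot\nu(y)$ is close to a positive number, so $\Im q>0$ in \eqref{om}. Since $\Im q^2=\sin2\theta>0$, we get $\Re q>0$.

\emph{Glancing chords: $L\theta\le b\le2b_0$.} At the point $y$ nearest to $\Re\gamma(z)$ we have $d(z,y)^2=-|\Im\gamma(z)|^2(1+O(b))$. So $|\Re\sigma d|\ge10\epsilon b$ there, with $\epsilon>0$ independent of $L$. If $|d(z,y)|\le2\epsilon b$, then $|d(x,y)|\le2\epsilon b+C\sqrt{bs}+Cs$ with $s=|x-z|$. In that case \eqref{crude} gives $|w_z(y)|\le Ce^{3\epsilon br}$, because $\rho/b\le M/L$ is small. If $|d(z,y)|\ge\epsilon b$, then \eqref{phi} applies, because $|y-\gamma(z)|^2\le|d|^2+2|\Im\gamma(z)|^2$. The maximum of $\Re\varphi$ over this set and over both branches is at least $9\epsilon b$, and is attained at an interior point. We show that this point is unique and nondegenerate.

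At such a point let $x,\omega,\xi,q$ be as in \eqref{zx} and \eqref{om}, and put $d=d(x,y)$, $p=\Re q$, $\tau=\frac12\sin2\theta$. Then $\omega$ is bounded and
\begin{equation}\label{par}
q=p+i\tau/p,\qquad|\xi|^2=\cos2\theta+p^2-\tau^2/p^2,\qquad\omega=e^{i\theta}(\xi-iq\nu).
\end{equation}
Taylor's formula for $f(y-d\omega)=0$ gives $|q|\le C|d|$, so $|\Im\omega|\le C|d|$. Since $\omega^2=1$,
\[
|d|^2|\Im\omega|^2+|\Im d|^2=|\Im\gamma(x)|^2\le Cb^2 .
\]
Hence $|\Im\omega|,|\Im d|\le C\sqrt{b_0}\ll\theta^{1/20}$, and \eqref{chord} applies. It gives $b\le C|\Im\omega|+C\rho$, and \eqref{par} gives $|\Im\omega|\le C|p|$. Therefore
\[
cL\theta\le cb\le|p|\le C\sqrt{b_0},\qquad|q|\le C/L+C\sqrt{b_0}.
\]
As $\Im\mu=O(p)$, we have $\Re\sigma d=p(\Re\mu+O(|q|))$. This is positive at the maximum, so $p>0$.

Now \eqref{par}, \eqref{chord}, $x=\pi(y-d\omega)$ and \eqref{zx} express $z$ as a function $\Pi$ of $y$, $\hat\xi=\xi/|\xi|$ and $p$. It is defined for $cL\theta\le p\le C\sqrt{b_0}$. Since $\theta=O(p|q|)$, we have
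\[
\Re\omega=\hat\xi+O(|q|),\qquad\Im\omega=-p(\nu+O(|q|)),\qquad\rho=O(Mp|q|).
\]
The map $\omega\mapsto\pi(y-\mu(\omega\cdot\nu)\omega)$ is real for real $\omega$. Expanding it at $\Re\omega$ gives
\[
\Re z=\pi(y)+O(M|q|),\qquad\Im z=p\big(\mu(y,\hat\xi)\,\pi'(y)\hat\xi+O(M|q|)\big).
\]
These estimates can be differentiated once in $y$, $\hat\xi$ and $\log p$, because $p\,\partial_pq=O(|q|)$. Use the coordinates $(y,\hat\xi,\log p)$ and $(z_0,z_1,\log b)$. In them $\Pi$ is $O(M|q|)$ close in $C^1$ to a fixed diffeomorphism $S\partial\Ob\times\R\to S\Sp\times\R$ of unit sphere bundles times a line, which commutes with translations of $\R$. For large $L$, it follows that $\Pi$ is an injective local diffeomorphism.

Injectivity of $\Pi$ gives uniqueness of the maximum. Differentiating $\Re\varphi'_y(\Pi,y)=0$ gives $\Re\varphi''_{yy}\,dy=-\Re(\varphi''_{yz}\,dz)$. Here $dz$ is arbitrary, and $\varphi''_{yz}$ is invertible by \eqref{mixed} and \eqref{chord}. So the maximum is nondegenerate.

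\emph{Conclusion.} In both ranges $\Re q>0$. So $(y,\xi)$ determines $\omega$ by \eqref{om}, then $d$ and $x$ by \eqref{chord}, and then $z$ by \eqref{zx}. Thus $\kappa$ is injective, and (ii) holds.

For $b\asymp b_0$ we have $|d|\ge cb_0$ at the peak. By \eqref{levi}, \eqref{mixed} and \eqref{chord}, the Levi form of $\Phi_1$ is there at least $cb_0^3=c\theta^{1/2}$. Put $\Psi=\Phi_1-C_3\theta\chi_1(b/b_0)$, where $\chi_1\ge0$ equals $1$ on $[0,\frac12]$ and vanishes on $[\frac34,\infty)$. The correction has Hessian $O(\theta b_0^{-2})=O(\theta^{2/3})$, so $\Psi$ is plurisubharmonic. On $Z_{3A\rho}$ both $\Phi_0$ and $\Phi_1$ are $O(\theta)$. So (iii) holds for large $C_3$.

The argument used a lower bound on the Hessian of $f_0$ and a fixed finite number of its derivatives. This gives the uniformity under \eqref{pinch}.
\end{proof}

\subsection{Analysis away from the real axis}\label{far}

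\begin{prop}\label{away}
For each $\theta_0>0$ there is $\epsilon_0>0$ such that $h_\Ob(\theta)$ exists for $\theta_0\le\theta\le\pi/2$ whenever $\|R-1\|_{C^2}<\epsilon_0$.
\end{prop}
\begin{proof}
First take $X=\partial\Ob=\Sp$ and the phase $\sigma d(z,y)$, where $d^2=2-2z\cdot y$. Write $y=s(\cos t\,z_0+\sin t\,z_1)+y''$, with $y''\perp z_0,z_1$ and $s=(1-|y''|^2)^{1/2}$. Then $z\cdot y=s\cos(t-ib)$ fills an ellipse, which is a segment if $b=0$. Where it is positive, the function $|\Re\sigma\sqrt{2-2\zeta}|$ is harmonic in $\zeta$ with nonzero gradient. So the maximum of $|\Re\sigma d|$ has $s=1$, and the derivative in $s$ is positive there; for $b=0$ this is immediate. For $s=1$,
\[
\Re\sigma d=2\sin\theta\cosh\tfrac b2\sin\tfrac t2+2\cos\theta\sinh\tfrac b2\cos\tfrac t2 .
\]
The maximum is therefore unique and nondegenerate, with value
\[
\Phi_*(b)=2\big(\sin^2\theta+\sinh^2\tfrac b2\big)^{1/2}.
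\]
We have $\omega\cdot y=-\omega\cdot z=d/2\ne0$. So the mixed Hessian is invertible, and $\Re q=\Phi_*/2>0$. Thus $(y,\xi)$ determines $\omega$ and $z=y-2(\omega\cdot y)\omega$, and $\kappa$ is an embedding. By \eqref{levi}, $\Phi_*(b(z))$ is strictly plurisubharmonic.

The function $\Phi_*$ is convex and grows exponentially. Choose $b_1$ so that its tangent line at $b_1$ has value less than $-4$ at $b=0$, and put $b_0=b_1+1$. Let $\tilde\Phi_*$ equal this tangent line for $b\le b_1$, and $\Phi_*$ for $b\ge b_1$. It is convex and increasing, so $\tilde\Phi_*(b(z))$ is plurisubharmonic.

Now take $\gamma(x)=(1-\delta)x$ and $\epsilon_0\ll\delta\ll(\rho\theta_0)^{N_0}$, with $\rho$ small. Lemma \ref{v} gives (i). As $\rho\to0$, the phase \eqref{phi} converges in $C^2$ to the one just studied, near its maxima. The exponent in \eqref{crude} converges uniformly to $|\Re\sigma d|$. Both limits are uniform for $z$ near $\overline{Z_{b_0}}$ and $\theta\ge\theta_0$. So for small $\rho$, (ii) holds, and $\Phi_1$ is $C^2$ close to $\Phi_*$. The function $\Psi=(\Phi_1-\frac12\Phi_*)+\frac12\tilde\Phi_*$ is plurisubharmonic, and is less than $-\frac12$ on $Z_{3A\rho}$. It satisfies (iii).
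\end{proof}

\section{Proof of the theorems}\label{s6}

From now on the obstacle satisfies the conclusion of Proposition \ref{as}.

\subsection{Resonances in every sector}
We prove Theorem \ref{t3}. We may assume that the closure of $\Gamma$ meets the real axis only at $0$. Put $\Gamma_1=\Gamma\cap\{|\lambda|<1\}$. Suppose that $r\Gamma_1$ contains $o(r^n)$ resonances along a sequence $r\to\infty$. After passing to a subsequence, $r^{-n}\log|D(r\lambda)|$ and $r^{-n}F(r\lambda)$ converge in $L^1_{\rm loc}(\Gamma_1)$ and almost everywhere to the same harmonic function $U$. By Lemma \ref{basic}, $U\ge c|\lambda|^n$.

Choose a point of convergence $\lambda_0$ with $|\lambda_0|=\epsilon$ small. Let $p\le C(\epsilon r)^{n-1}$ be the number of singular values of $J_{r\lambda_0}$ larger than $1$. The functions
\[
V_r(\lambda)=r^{-n}\log\big\|\textstyle\bigwedge^pJ_{r\lambda}\big\|
\]
are subharmonic, and are at most $C\epsilon^{n-1}$ on $\Gamma_1$. Also $V_r(\lambda)\le r^{-n}F(r\lambda)$, with equality at $\lambda_0$. A subsequence converges in $L^1_{\rm loc}$ to a subharmonic $V\le U$, and $V(\lambda_0)\ge\limsup V_r(\lambda_0)=U(\lambda_0)$. By the maximum principle $V=U$. So $c|\lambda|^n\le C\epsilon^{n-1}$ on $\Gamma_1$, which is false for small $\epsilon$. \qed

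\subsection{Weyl's law}
We prove Theorems \ref{t1} and \ref{t2}. For strictly convex $\Ob$, let $\Sigma=\{\lambda\neq0:-\theta_0<\arg\lambda\le0\}$, with $\theta_0$ from Proposition \ref{near}. Under \eqref{pinch}, let $\Sigma$ be the closed lower half-plane without $0$. By Propositions \ref{near} and \ref{away} and dominated convergence, $r^{-n}F(r\lambda)$ converges in $L^1$ on compact subsets of $\Sigma$ to
\[
U(te^{-i\theta})=t^nh_\Ob(\theta).
\]
By Proposition \ref{as}, so does $r^{-n}\log|D(r\lambda)|$.

Let $\chi$ be smooth with compact support in $\Sigma$; it need not vanish on the real axis. Since $|D|=1$ there, Green's formula gives, for large $r$,
\[
\sum_j\chi(\lambda_j/r)=\frac1{2\pi}\int_\Sigma\log|D(r\lambda)|\,\Delta\chi(\lambda)+\frac1{2\pi}\int_\R\arg D(rx)\,\partial_x\chi(x)\,dx,
\]
where the $\lambda_j$ are the resonances. By \eqref{phase}, the measures $r^{-n}\sum\delta_{\lambda_j/r}$ converge vaguely on $\Sigma$ to the measure $\mathfrak m$ given by
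\begin{equation}\label{m}
\int\chi\,d\mathfrak m=\frac1{2\pi}\int_\Sigma U\Delta\chi-n\tau_\Ob\int_\R\chi(x)x^{n-1}dx .
\end{equation}
This measure is homogeneous of degree $n$, so it gives no mass to circles centred at $0$. The resonances with $|\lambda|\le\epsilon r$ number $O(\epsilon^nr^n)$. Hence $r^{-n}N(r,\theta)$ converges to
\[
c_\Ob(\theta)=\mathfrak m\{0<|\lambda|\le1,\ -\theta\le\arg\lambda\le0\}
\]
at each continuity point of $c_\Ob$. By Theorem \ref{t3}, $c_\Ob$ is positive and strictly increasing. Formula \eqref{m} involves only $\Ob$. Each shape satisfies the conclusion of Proposition \ref{as} for some Robin coefficient, so $c_\Ob$ has these properties for every strictly convex $\Ob$. This proves Theorem \ref{t2}.

Under \eqref{pinch}, $r^{-n}N(r)$ converges to $C_\Ob=\mathfrak m\{0<|\lambda|\le1\}>0$. For radial $\chi$, formula \eqref{m} reads
\[
nC_\Ob\int_0^\infty\chi(t)t^{n-1}dt=\Big(\frac{n^2}{2\pi}\int_0^\pi h_\Ob(\theta)\,d\theta-2n\tau_\Ob\Big)\int_0^\infty\chi(t)t^{n-1}dt .
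\]
This is \eqref{weyl}, and Theorem \ref{t1} is proved. \qed

\end{document}
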